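\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\m}{\mathfrak m}

\begin{document}
\title[The turbulent limit of the binormal flow]{The turbulent limit of the binormal curvature flow\\ and the kinetic equation for solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the binormal flow of a slowly modulated helical filament with about $1/\e$ turns. This is the semiclassical limit of the focusing cubic Schr\"odinger equation, whose formal limit is an ill-posed elliptic system. We perturb the filament by a small noise, which may be as weak as $e^{-o(1/\e)}$. We prove that the macroscopic evolution then converges, for all times, to a deterministic limit that does not depend on the size of the noise. No analyticity is assumed. The limit is the unique solution of a problem for subharmonic functions of the spectral parameter, and it satisfies the El--Kamchatnov kinetic equation for a gas of solitons. In some cases we compute it, and find that it departs at once from the formal limit.
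\end{abstract}

\section{Introduction}
In this article we determine the large-scale motion, under the binormal curvature flow, of a vortex filament with a very large number of turns. In this regime the flow amplifies tiny perturbations in a negligible time. We show that the resulting disordered motion nevertheless obeys a deterministic law, the kinetic equation of a gas of solitons.

\subsection{The binormal flow as a model of turbulence}
A curve $\chi(s,y)\in\R^3$, with time $s$ and arclength $y$, moves by the binormal flow if
\begin{equation}\label{BF}
\partial_s\chi=\partial_y\chi\wedge\partial_y^2\chi .
\end{equation}
Let $\kappa$ and $\tau$ be its curvature and torsion. Hasimoto \cite{Ha} found that, up to a time-dependent phase, $q=\frac\kappa2e^{i\int\tau\,dy}$ solves
\begin{equation}\label{NLS}
iq_s+q_{yy}+2|q|^2q=0 .
\end{equation}
Conversely, a solution of \eqref{NLS} gives a solution of \eqref{BF}, with $\kappa^2=4|q|^2$ and $\kappa^2\tau=4\Im(\bar qq_y)$.

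One would like to know which features of turbulence can be proved for this model; see \cite{BV2,DMV}. Following the simulations of de la Hoz and Vega \cite{DHV}, Banica and Vega \cite{BV} constructed polygonal filaments whose corner trajectories converge to Riemann's multifractal function. Their filaments have a fixed number of turns and vanishing angles, so the cubic term disappears in the limit. Their time of existence also shrinks as the number of turns grows. We consider the opposite regime, in which the number of turns tends to infinity and the cubic term dominates.

\subsection{Slowly modulated helices and the semiclassical limit}
Let $A$ and $S$ be smooth real functions, with $A$ and $k=S'$ of period $1$. The datum
\begin{equation}\label{wkb}
q_0(y)=A(\e y)e^{iS(\e y)/\e}
\end{equation}
describes a filament that is locally a helix of curvature $2|A|$ and torsion $k$. We let $\e\to0$ along any sequence for which $q_0$ has period $L=1/\e$, and we use the macroscopic variables $(t,x)=(\e s,\e y)$.

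Formally, $\rho=\kappa^2/4$ and $\tau$ solve in the limit the long-wave form of the equations of Betchov and Da Rios \cite{Be}:
\begin{equation}\label{BD}
\rho_t+(2\tau\rho)_x=0,\qquad \tau_t+(\tau^2-2\rho)_x=0 .
\end{equation}
This is a gas with negative pressure. The system is elliptic, and its Cauchy problem is ill-posed outside the analytic class \cite{Me}. For analytic data it was justified for short times by G\'erard \cite{Ge}. Beyond the first singularity, Riemann--Hilbert methods have described special families of data \cite{KMM,TVZ,JM}. The dependence on analyticity is examined in \cite{CM}. To our knowledge, there has been no counterpart for general data of the global theory of Lax and Levermore \cite{LL} for the KdV equation.

\subsection{Numerical evidence and the kinetic equation}
Simulations show that a weak noise turns a plane wave of \eqref{NLS} into a disordered state with reproducible statistics \cite{AZ}, an instance of what Zakharov called integrable turbulence. In \cite{G+} these statistics were reproduced numerically by a dense gas of solitons.

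A soliton is labeled by a point $\lambda=\xi+i\eta$ of the upper half-plane $\C_+$. It has mass $4\eta$ and free velocity $-4\xi$. Extending work of Zakharov \cite{Za}, El and Kamchatnov \cite{EK} proposed that the density $f(t,x,d\lambda)$ of a gas of solitons satisfies
\begin{equation}\label{kin}
\partial_tf+\partial_x(vf)=0,\qquad
v(\lambda)=-4\xi+\frac1\eta\int G(\lambda,\zeta)\big(v(\lambda)-v(\zeta)\big)f(d\zeta),
\end{equation}
where $G(\lambda,\zeta)=\log\big|\frac{\lambda-\bar\zeta}{\lambda-\zeta}\big|$. A formal derivation from finite-gap solutions is given in \cite{ET}. The associated integral equations are studied in \cite{KT}, and the velocity formula is proved for a special mKdV gas in \cite{GG}.

Equations of this kind have been derived for hard rods \cite{BDS}, for the box-ball system \cite{CS}, and recently for the Toda lattice by Aggarwal and Nicoletti \cite{Ag,AN}. The Lax operator of the Toda lattice is self-adjoint, while that of \eqref{NLS} is not. We know of no earlier derivation of \eqref{kin} from the Cauchy problem for \eqref{NLS}.

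\subsection{Presentation of the results}
Let $W=\sum g_je_j$, where the $g_j$ are independent standard real Gaussian variables and $(e_j)$ is an orthonormal basis of $H^3(\R/L\Z;\C)$, seen as a real Hilbert space. This is a stationary field in $H^2$ whose amplitude and correlation length are of order one. We solve \eqref{NLS} with
\begin{equation}\label{data}
q(0)=q_0+\delta W,\qquad \delta|\log\e|\to0,\qquad \e\log\delta\to0 .
\end{equation}
For example, $\delta=\e^{100}$ and $\delta=e^{-1/\sqrt\e}$ are allowed.

Equation \eqref{NLS} is the compatibility condition of the Zakharov--Shabat system $\Psi_y=U\Psi$, $\Psi_s=V\Psi$, $\Psi(0,0)=I$ (see \cite{FT}). Here $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices and
$$
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\quad U=-i\lambda\sigma_3+Q,\quad
V=-2i\lambda^2\sigma_3+2\lambda Q+i\begin{pmatrix}|q|^2&q_y\\ \bar q_y&-|q|^2\end{pmatrix}.
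$$
For two macroscopic points $P=(t,x)$ and $P'=(t',x')$ we set
$$
d_\e(P,P',\lambda)=\e\log\big\|\Psi(P'/\e,\lambda)\Psi(P/\e,\lambda)^{-1}\big\| .
$$
This function is subharmonic in $\lambda$. When $t=t'$, the measure $\frac1{2\pi}\Delta_\lambda d_\e$ counts the solitons between $P$ and $P'$. Indeed, up to $O(\e)$, $d_\e$ is $\e$ times the logarithm of the modulus of the characteristic function of the eigenvalue problem on that arc, averaged over boundary conditions.

The initial filament enters only through
\begin{equation}\label{B}
\gamma_0(x,\lambda)=\Big|\Im\sqrt{(\lambda+k(x)/2)^2+A(x)^2}\Big|,\qquad B(x,\lambda)=\int_0^x\gamma_0(X,\lambda)\,dX .
\end{equation}
The function $\gamma_0(x,\cdot)$ vanishes on the slit $\{\xi=-k(x)/2,\ \eta\le|A(x)|\}$ and is positive and harmonic elsewhere in $\C_+$. The measure $\frac1{2\pi}\Delta\gamma_0$ has density $\eta/(\pi\sqrt{A^2-\eta^2})$ on the slit. Throughout, functions of $\lambda$ that agree almost everywhere are identified.

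\begin{theorem}\label{th}
Assume that $k$ is not constant or that $A$ vanishes somewhere. Let $q$ solve \eqref{NLS} with the datum given by \eqref{wkb} and \eqref{data}.

\smallskip\noindent
{\rm(i)} For every $(t,x)\in\R^2$ there is a unique function $J(t,x,\cdot)$ on $\C_+$ such that
\begin{equation}\label{adm}
|J(t,x,\cdot)-B(X,\cdot)|\ \text{ is subharmonic for every }X\in\R,
\end{equation}
and such that, for some $C=C(t,x)$ and almost every $R\ge1$,
\begin{equation}\label{growth}
|J|\le C\eta(1+|\xi|),\qquad \int_0^\pi\big|J-\eta(x+4\xi t)\big|(Re^{i\theta})\sin\theta\,d\theta\le C .
\end{equation}
It is nondecreasing in $x$. For all $P$ and $P'$, in probability,
$$
d_\e(P,P',\cdot)\longrightarrow|J(P',\cdot)-J(P,\cdot)|\quad\text{in }L^1_{loc}(\C_+).
$$

\noindent
{\rm(ii)} The function $J$ is locally Lipschitz in $(t,x)$, and $f=\frac1{2\pi}\Delta_\lambda\partial_xJ$ is a nonnegative measure. There is a bounded function $v$ such that \eqref{kin} holds: the first equation in distributions, and the second for almost every $(t,x)$ and $f(t,x)$-almost every $\lambda$. The curvature and torsion, evaluated at $(t/\e,x/\e)$, satisfy in probability
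\begin{equation}\label{obs}
\kappa^2\rightharpoonup16\int\eta\,f(t,x,d\lambda),\qquad \kappa^2\tau\rightharpoonup-32\int\xi\eta\,f(t,x,d\lambda).
\end{equation}
The first limit holds as measures in $x$ for every $t$, and the second as distributions in $(t,x)$.

\smallskip\noindent
{\rm(iii)} Suppose that $1+2tk'>0$ everywhere and that $tk'\ge0$ wherever $A\ne0$. Then the limit of $\kappa^2dx$ at time $t$ is the image of $4A^2dX$ under $X\mapsto X+2tk(X)$.
\end{theorem}

The theorem has the following consequences.
\begin{itemize}
\item A planar filament, $k=0$, whose curvature vanishes somewhere is macroscopically frozen: $\kappa^2\rightharpoonup4A^2$ for all $t$. For nonconstant $A$ this contradicts \eqref{BD}, which predicts $\rho_{tt}=-4(\rho\rho_x)_x$ at $t=0$.
\item A packet with increasing torsion spreads like a gas without pressure.
\item The limit of $\kappa^2$ never exceeds $8\sup(A^2+k^2/4)$, even under compression; see \S\ref{sobs}.
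\item The threshold for the noise is the right one. If $A,S$ are analytic and $\delta\le e^{-c/\e}$, then \eqref{BD} holds for a short time, by \cite{Ge} and Gronwall's inequality. The conclusion then fails for $k=0$ and $A=\sin2\pi x$.
\end{itemize}
The theorem does not cover filaments with constant torsion and nowhere vanishing curvature, such as the exact helix. We also do not identify higher moments such as $\kappa^4$, or any multifractal exponent.

The form \eqref{wkb} is needed only to compute $B$. The next statement allows arbitrary microscopic structure, and in particular random gases of solitons.

\begin{theorem}\label{thgen}
Let $q_0\in H^2(\R/L\Z)$ be deterministic, or random and independent of $W$, with $\|q_0\|_{H^2}\le e^{o(1/\e)}$ surely. Let $q(0)=q_0+\delta W$, where $\delta\le1$ and $\e\log\delta\to0$. Assume that $\e\|q(0)\|_{L^2}^2\le m_0$ with probability tending to one. Assume also that, for a deterministic function $B$ with $B(0,\cdot)=0$,
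\begin{equation}\label{H}
d_\e((0,a),(0,b),\lambda)\to B(b,\lambda)-B(a,\lambda)\quad\text{in probability}
\end{equation}
for all $0\le a\le b\le1$ and $\lambda\in\C_+$. Finally, assume that $\Gamma:=B(1,\cdot)$ is locally bounded below by positive constants.

Extend $B$ by $B(X+1,\cdot)=B(X,\cdot)+\Gamma$. Then part {\rm(i)} of Theorem \ref{th} holds. If $\Delta\Gamma$ has bounded support, then part {\rm(ii)} holds too, except possibly \eqref{obs}.
\end{theorem}

Let us describe the proof. The solutions of the Zakharov--Shabat system contain a growing and a decaying Floquet solution. If these two are not exponentially close to being parallel, then $d_\e$ is approximately the absolute value of the increment of a scalar function $J_\e$. The subharmonicity of $d_\e$ then gives \eqref{adm}, and a comparison principle gives uniqueness. Condition \eqref{adm} plays the role of Kruzhkov's entropy inequalities. The idea of solving kinetic equations like \eqref{kin} through a potential, separately at each point $(t,x)$, appears in \cite{DSY,HD}.

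The main difficulty is to keep the two Floquet solutions apart. At time zero the noise does this, as in the regularization of non-self-adjoint spectra by \'Sniady \cite{Sn} and by Hager and Sj\"ostrand \cite{HS}. At later times the law of the solution is unknown, and the available bound on the derivative of the flow is exponentially large.

We overcome this with the identity \eqref{key}. It writes the time derivative of a \emph{quadratic} function of the monodromy matrix as the derivative of a \emph{linear} one along a vector field that commutes with the flow. This derivative can be carried back to time zero and integrated by parts against the noise. The resulting differential inequality has the form $E'\le e^{o(1/\e)}\sqrt E$, and excludes exponential growth.

In \S\ref{s1} and \S\ref{s2} we prove the first two parts of Theorem \ref{th}, together with Theorem \ref{thgen}. They rely on two estimates for the monodromy matrix, which are proved independently in \S\ref{s3} and \S\ref{s4}. The third part is proved in \S\ref{s5}.

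\section{Proof of the first part of Theorem \ref{th}}\label{s1}
The data of Theorem \ref{th} satisfy the assumptions of Theorem \ref{thgen}. Indeed, \eqref{H} is Lemma \ref{wkblemma} below, and $\Gamma$ is continuous and positive because no point of $\C_+$ lies on all the slits. So we work under the assumptions of Theorem \ref{thgen}, on the event that the conserved mass satisfies $\e\|q\|_{L^2}^2\le m_0$.

The monodromy matrix is $M(s,y,\lambda)=\Psi(s,y+L)\Psi(s,y)^{-1}$. It satisfies $M_y=[U,M]$ and $M_s=[V,M]$, so
$$r=(1+|\tr M|^2)^{1/2}$$
does not depend on $(s,y)$. Propositions \ref{p0} and \ref{pt} give, for each $\lambda\in\C_+$ and each $t$,
\begin{equation}\label{input}
\e\log r\to\Gamma(\lambda),\qquad \sup_y\,\e\log^+\big(\|M(t/\e,y,\lambda)\|/r\big)\to0\quad\text{in probability}.
\end{equation}
The standard facts on subharmonic functions used below can be found in \cite{AG}.

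\subsection{Two deterministic bounds}
The Hermitian parts of the Lax matrices are
\begin{equation}\label{herm}
\tfrac12(U+U^*)=\eta\sigma_3,\qquad \tfrac12(V+V^*)=\eta(4\xi\sigma_3+2iQ).
\end{equation}
For a function $u$ on $\C_+$ we put
$$\m_R(u)=\frac{4R}\pi\int_0^\pi u(Re^{i\theta})\sin\theta\,d\theta .$$
Expanding the logarithm gives
\begin{equation}\label{mG}
\m_R(G(\cdot,\zeta))=4\,\Im\zeta\,\min(1,R^2/|\zeta|^2).
\end{equation}

\begin{lemma}
With $h=|t-t'|$ we have
\begin{equation}\label{equi}
0\le d_\e(P,P',\lambda)\le\eta\big(|x-x'|+4|\xi|h+C(h+h^{2/3})\big).
\end{equation}
For $a<b$ and $R>0$ we have
\begin{equation}\label{trace}
\m_R\big(\eta(b-a)-d_\e((t,a),(t,b),\cdot)\big)\le\e\int_{a/\e}^{b/\e}|q(t/\e,y)|^2dy .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{herm}, $d_\e$ is at most the integral of $\eta|dx|+\eta(4|\xi|+2|q|)|dt|$ along any path from $P$ to $P'$. Let $\ell=\min(1,h^{2/3})$. There is $x''\in[x,x+\ell]$ at which the integral of $|q|$ between $t$ and $t'$ is at most $h\sqrt{m_0/\ell}$. Moving in time at $x''$ gives \eqref{equi}.

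Let $\Phi$ be the transfer matrix across $[a/\e,b/\e]$, and let $\mu$ be the mass of $q$ on this interval. The function $\alpha=e^{i\lambda(b-a)/\e}\Phi_{11}$ is holomorphic and bounded by $1$ in $\C_+$. Its Volterra series gives $\alpha(i\eta)=1-\mu/(2\eta)+o(1/\eta)$.

By the Riesz--Herglotz representation,
$$-\log|\alpha|=c\eta+\int_{\overline{\C_+}}K(\cdot,\zeta)\,\nu(d\zeta),\qquad c\ge0,\quad\nu\ge0 .$$
Here $K=G/(4\Im\zeta)$ for $\zeta\in\C_+$, and $K=\eta/(2|\lambda-\zeta|^2)$ for real $\zeta$. Since $2\eta K(i\eta,\zeta)\to1$ as $\eta\to\infty$, Fatou's lemma shows that $c=0$ and that $\nu$ has mass at most $\mu$. By \eqref{mG} and its limit for real $\zeta$, we get $\m_R(-\log|\alpha|)\le\mu$. As $\|\Phi\|\ge|\Phi_{11}|$, this proves \eqref{trace}.
\end{proof}

\subsection{The Floquet solutions}
If $|\tr M|>2$, then $M$ has eigenvalues $\mu^{\pm1}$ with $|\mu|>1$. Let $u^\pm(s,y)$ be vector solutions of the Zakharov--Shabat system with $u^\pm(s,y+L)=\mu^{\pm1}u^\pm(s,y)$ and $\det(u^+,u^-)=1$. We define
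$$J_\e(P,\lambda)=\e\log\frac{|u^+(P/\e)|}{|u^+(0,0)|}.$$
When $|\tr M|\le2$ we put $J_\e=0$. In both cases $|J_\e(P)-J_\e(P')|\le d_\e(P,P')$.

\begin{lemma}\label{floq}
For each $\lambda,X,P,P'$ we have, in probability,
\begin{equation}\label{tree}
J_\e(0,X,\lambda)\to B(X,\lambda),\qquad d_\e(P,P',\lambda)-|J_\e(P,\lambda)-J_\e(P',\lambda)|\to0 .
\end{equation}
If $|\tr M|>2$ and $\omega_\e=\eta-\e\log|\mu|$, then
\begin{equation}\label{asy}
|J_\e(t,x,\lambda)-\eta(x+4\xi t)|\le(|x|+2)\,\omega_\e+|t|\big(4|\xi|\omega_\e+3\sqrt{m_0\eta\omega_\e}\big).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{input}, $|\tr M|\ge3$ with probability tending to one, and $J_\e(0,1)=\e\log|\mu|\to\Gamma$. For $0\le X\le1$, assumption \eqref{H} gives
$$J_\e(0,X)\le B(X)+o(1),\qquad J_\e(0,1)-J_\e(0,X)\le\Gamma-B(X)+o(1).$$
Hence $J_\e(0,X)\to B(X)$. Other values of $X$ follow from $J_\e(t,x+1)=J_\e(t,x)+\e\log|\mu|$.

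The spectral projection of $M$ onto $u^+$ is $(M-\mu^{-1})/(\mu-\mu^{-1})$, and its norm is $|u^+||u^-|$. Thus $|u^+||u^-|\le C\|M\|/r$ when $|\tr M|\ge3$. Expanding in the basis $u^\pm$ gives
$$\|\Psi(P'/\e)\Psi(P/\e)^{-1}\|\le|u^+(P'/\e)||u^-(P/\e)|+|u^-(P'/\e)||u^+(P/\e)| .$$
The second limit in \eqref{tree} now follows from \eqref{input}.

Let $c=\langle u^+,\sigma_3u^+\rangle/|u^+|^2$ and $E=\eta(x+4\xi t)-J_\e$. By \eqref{herm},
$$E_x=\eta(1-c)\ge0,\qquad\int_0^1E_x\,dx=\omega_\e,\qquad |E_t|\le4|\xi|E_x+2\eta|q|\sqrt{1-c^2}.$$
By Cauchy--Schwarz, the time derivative of $\int_0^1E\,dx$ is at most $4|\xi|\omega_\e+2\sqrt{2m_0\eta\omega_\e}$ in modulus. Also $E$ differs from this average by at most $(|x|+1)\omega_\e$, and $E(0,0)=0$. This gives \eqref{asy}.
\end{proof}

\subsection{A comparison principle}
Write $B_X=B(X,\cdot)$. By \eqref{H} and \eqref{equi}, for $X<Y$ the function $B_Y-B_X$ is subharmonic and lies between $0$ and $\eta(Y-X)$. We call a locally bounded function $J$ on $\C_+$ \emph{admissible} if $|J-B_X|$ is subharmonic for every $X$.

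\begin{lemma}\label{comp}
If $J_1$ and $J_2$ are admissible, then $(J_1-J_2)_+$ is subharmonic.
\end{lemma}
\begin{proof}
We work in a disc with closure in $\C_+$. Since $\Gamma$ is bounded below there, $B_{-n}\le J_i\le B_n$ for some integer $n$. Bounded subharmonic functions belong to $H^1_{loc}$. Hence so do all the $B_X$, and so does $J_i=B_{-n}+|J_i-B_{-n}|$.

Let $u=J_1-J_2$ and $\sigma>0$. Choose finitely many points $X_j$, from $-n$ to $n$, such that consecutive functions $B_{X_j}$ differ by at most $\sigma/2$. Put
$$p_j=\min\big((J_1-B_{X_j})_+,\,(B_{X_j}-J_2)_+\big).$$
Then $\sum p_j\ge\sigma/4$ on $\{u>\sigma\}$.

Let $\phi\ge0$ be a test function, and let $\theta$ be smooth, nondecreasing and zero on $(-\infty,\sigma]$. The functions
$$\phi_j=\frac{\phi\,\theta(u)\,p_j}{\max(\sum_ip_i,\sigma/4)}$$
are nonnegative, belong to $H^1$, and add up to $\phi\,\theta(u)$.

On $\{p_j>0\}$ the function $u$ equals the subharmonic function $u_j=|J_1-B_{X_j}|+|J_2-B_{X_j}|$. So $\nabla u=\nabla u_j$ almost everywhere on this set, while $\nabla\phi_j=0$ almost everywhere outside it. Therefore
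$$\int\nabla\phi_j\cdot\nabla u=\int\nabla\phi_j\cdot\nabla u_j\le0 .$$
Summing in $j$ gives
$$\int\theta(u)\nabla\phi\cdot\nabla u\le-\int\phi\,\theta'(u)|\nabla u|^2\le0 .$$
We let $\sigma\to0$ and $\theta\to\mathbf 1_{(0,\infty)}$, and obtain $\int\nabla\phi\cdot\nabla u_+\le0$.
\end{proof}

We also use the following Phragm\'en--Lindel\"of principle.

\begin{lemma}\label{PL}
Let $u$ be subharmonic in $\C_+$, with $0\le u\le C\eta(1+|\xi|)$. If $\int_0^\pi u(Re^{i\theta})\sin\theta\,d\theta\le C$ for almost every $R\ge1$, then $u=0$.
\end{lemma}
\begin{proof}
The Poisson formula in a half-disc gives $u(\lambda)\le C'\eta/R$ for $|\lambda|\le R/2$. We let $R\to\infty$.
\end{proof}

Apply these two lemmas to $(J_1-J_2)_+$. They show that \eqref{adm} and \eqref{growth} have at most one solution. They also show that solutions corresponding to $(t,a)$ and $(t,b)$, with $a<b$, satisfy $J(t,a)\le J(t,b)$.

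\subsection{Passage to the limit}
By \eqref{equi} and dominated convergence, the limits \eqref{tree} hold in $L^1_{loc}(\C_+)$, in probability. From any sequence $\e\to0$ we extract a subsequence along which, almost surely, the following hold:
\begin{itemize}
\item the limits \eqref{tree} hold in $L^1_{loc}$ for all rational $X,P,P'$;
\item the mass bound holds for small $\e$;
\item $\mathbf 1_{\{|\tr M|\le2\}}\to0$ in $L^1_{loc}$.
\end{itemize}
Fix such an outcome. A locally bounded family of subharmonic functions is precompact in $L^1_{loc}$. On a given compact subset of $\C_+$, and for a large enough integer $n$, \eqref{tree} gives
$$J_\e(P)=d_\e((0,-n),P)-n\Gamma+o(1)\quad\text{in }L^1 .$$
Hence $J_\e(P)$ is precompact in $L^1_{loc}$ for rational $P$. By the equicontinuity \eqref{equi}, we can extract limits $J(P)$ for all $P$ at once.

These limits satisfy
\begin{equation}\label{props}
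\begin{gathered}
J(0,x)=B_x,\qquad J(t,x+1)=J(t,x)+\Gamma,\\
|J(P)-J(P')|=\lim d_\e(P,P')\ \text{ is subharmonic}.
\end{gathered}
\end{equation}
In particular \eqref{adm} holds. The first bound in \eqref{growth} follows from \eqref{equi}. The second follows from the limit of \eqref{asy}, because \eqref{trace} gives $\m_R(\eta-\Gamma)\le m_0$ for almost every $R$.

This proves existence. By uniqueness, the limit depends neither on the outcome nor on the subsequences. This proves convergence in probability, and completes part (i).

\section{Proof of the second part of Theorem \ref{th}}\label{s2}
Let $\Sigma$ be the support of $\Delta\Gamma$, and choose $R_0>\sup_\Sigma|\lambda|$. Locally in $\lambda$, both $n\Gamma+J$ and $n\Gamma-J$ are subharmonic for large $n$. Hence every $J(P)$ is harmonic outside $\Sigma$.

\subsection{Finite speed of propagation}
\begin{lemma}\label{speed}
Let $R\ge R_0$ and $h\in\R$. In the half-disc $|\lambda|<R$ we have
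$$J(t,x-16R|h|)\le J(t+h,x)\le J(t,x+16R|h|).$$
\end{lemma}
\begin{proof}
Let $u=J(t+h,x)-J(t,x+16R|h|)$. By Lemma \ref{comp}, $u_+$ is subharmonic. Consider the harmonic function
\begin{align*}
H&=\Im\Big(2h\big(\lambda^2+R^4\lambda^{-2}\big)-16R|h|\big(\lambda+R^2\lambda^{-1}\big)\Big)\\
&=\eta\Big(1-\frac{R^2}{|\lambda|^2}\Big)\Big(4\xi h\Big(1+\frac{R^2}{|\lambda|^2}\Big)-16R|h|\Big).
\end{align*}
For $h\ne0$ the last factor is negative on $R/2\le|\lambda|\le2R$. Let $\tilde H=H$ for $|\lambda|\ge R$ and $\tilde H=0$ for $|\lambda|<R$. Near $|\lambda|=R$ we have $\tilde H=\min(H,0)$, so $\tilde H$ is superharmonic.

Inside the half-disc, $(u-\tilde H)_+=u_+$. Near its boundary arc and outside it, $u$ is harmonic. Thus $(u-\tilde H)_+$ is subharmonic in $\C_+$. By \eqref{growth} it satisfies the assumptions of Lemma \ref{PL}, so it vanishes. This is the upper bound, and the lower bound is symmetric.
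\end{proof}

\subsection{The kinetic equation}
Since $|J(t,b)-J(t,a)|\le\eta|b-a|$, Lemma \ref{speed} shows that $J$ is Lipschitz in $(t,x)$, locally uniformly in $\lambda$. As a map into $L^2$ of each half-disc, it is therefore differentiable at almost every $(t,x)$. Fix such a point.

By \eqref{props}, $|J_t+cJ_x|$ is subharmonic for every $c\in\R$, and $J_x$ is subharmonic with $0\le J_x\le\eta$. By Lemma \ref{speed}, the functions $16R_0J_x\pm J_t$ are nonnegative for $|\lambda|<R_0$, and hence subharmonic there. So
$$f=\frac1{2\pi}\Delta J_x\ge0,\qquad g=-\frac1{2\pi}\Delta J_t$$
are measures supported in $\Sigma$, with $|g|\le16R_0f$. We write $g=vf$ with $|v|\le16R_0$. The equation $\partial_tf+\partial_x(vf)=0$ is then the identity $J_{xt}=J_{tx}$.

By reflection, $J-\eta(x+4\xi t)$ extends to a harmonic function on $|\lambda|\ge R_0$ that is odd in $\eta$. Since $|\sin n\theta|\le n\sin\theta$, \eqref{growth} excludes all growing terms from its Fourier expansion. So this function, and its difference quotients in $(t,x)$, are bounded there by their maxima on $|\lambda|=R_0$.

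It follows that $J_x-\eta$ and $J_t-4\xi\eta$ are bounded in $\C_+$. They also vanish on the real axis. With the notation $Gf=\int G(\cdot,\zeta)f(d\zeta)$, the Riesz representation gives
\begin{equation}\label{riesz}
J_x=\eta-Gf,\qquad J_t=4\xi\eta+G(vf).
\end{equation}
We use these formulas to define $J_x$ and $J_t$ at every $\lambda$.

Let $p=J_t+cJ_x$, which is locally a difference of bounded subharmonic functions. Its mollifications converge to it boundedly at every point, and also in $H^1_{loc}$. The same is true of $|p|$. Hence, for every test function $\phi\ge0$,
$$\int\phi\,p\,d(\Delta p)=-\int\nabla(\phi p)\cdot\nabla p=-\int\nabla(\phi|p|)\cdot\nabla|p|=\int\phi\,|p|\,d(\Delta|p|)\ge0 .$$
Since $\Delta p=2\pi(c-v)f$, we obtain
$$(J_t+cJ_x)(c-v)\ge0\quad f\text{-almost everywhere, for all rational }c .$$
Letting $c$ tend to $v$ from both sides gives $J_t+vJ_x=0$, $f$-almost everywhere. By \eqref{riesz}, this is the second equation in \eqref{kin}. Theorem \ref{thgen} is proved.

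\subsection{Curvature and torsion}\label{sobs}
We return to the data \eqref{wkb}. For every $t$, the first formula in \eqref{riesz} holds for almost every $x$. By \eqref{mG}, for $R\ge R_0$,
$$\rho:=4\int\eta\,f(d\lambda)=\m_R(\eta-J_x).$$
In particular $\rho\le\m_{R_0}(\eta)=2R_0^2$, which is the bound stated in the Introduction. The measure $\int_0^1f\,dx=\frac1{2\pi}\Delta\Gamma$ does not depend on $t$. Using the explicit density on the slits, we get
\begin{equation}\label{tot}
\int_0^1\rho\,dx=\int_0^1A^2dx,\qquad -16\int_0^1\!\!\int\xi\eta\,f(d\lambda)\,dx=\int_0^12kA^2dx .
\end{equation}

Average \eqref{trace} over $R\in[R_0,2R_0]$ and use part (i). For $a<b$ this gives
$$\int_a^b|q(t/\e,x/\e)|^2dx\ge\int_a^b\rho\,dx-o(1)\quad\text{in probability}.$$
For $b<a+1$, apply the same bound on $[b,a+1]$. The total mass is conserved and tends to $\int_0^1A^2$, so by \eqref{tot} both inequalities are asymptotic equalities. This proves the first limit in \eqref{obs}.

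Let $j=4\int\eta\,vf(d\lambda)=\m_R(J_t-4\xi\eta)$, so that $\rho_t+j_x=0$. Multiply the second equation in \eqref{kin} by $\eta$ and integrate against $f$. The double integral converges absolutely because $Gf\le\eta$, and it vanishes by antisymmetry. Thus $j=-16\int\xi\eta\,f(d\lambda)$.

The microscopic current $j_\e=2\Im(\bar qq_y)$ satisfies $\partial_t|q|^2+\partial_xj_\e=0$. Hence $\partial_x(j_\e-j)\to0$ in distributions. The momentum $\int_0^1j_\e\,dx$ is conserved and tends to $\int_0^12kA^2$, which equals $\int_0^1j\,dx$ by \eqref{tot}. Therefore $j_\e\to j$. Since $\kappa^2\tau=2j_\e$, part (ii) is proved.

\section{An estimate for the monodromy matrix at the initial time}\label{s3}
In this section and the next, $\lambda\in\C_+$ is fixed. We use only the assumptions of Theorem \ref{thgen} on $\|q_0\|_{H^2}$ and on $\delta$. The letter $\Lambda$ denotes deterministic quantities such that $\e\log\Lambda\to0$; it may change from line to line.

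Let $\Phi(y',y)$ be the transfer matrix at time zero. We cut the period into $n$ blocks of length $\ell=L/n$. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, we set
$$\Phi_j=\Phi((j+1)\ell,j\ell),\qquad \mathcal P=\prod_{j=0}^{n-1}\|\Phi_j\|_2 .$$

\begin{prop}\label{p0}
One can choose $n\to\infty$ with $\ell\to\infty$, and $\Lambda_0=e^{o(1/\e)}$, such that with probability tending to one
$$\mathcal P\le\Lambda_0\,r,\qquad\|q(0)\|_{H^2}\le\Lambda_0 .$$
\end{prop}
Since $r\le3\|M(0,0)\|\le3\mathcal P$, this proposition and \eqref{H} give the first limit in \eqref{input}.

\begin{proof}
We have $\E\|W\|_{H^2}^2\le CL$. So there is $\Lambda_1=e^{o(1/\e)}$, with $\Lambda_1\ge L+|\lambda|$, such that $\|q(0)\|_{H^2}\le\Lambda_1$ with probability tending to one.

Let $c>0$ be a small absolute constant and let $\beta=c/\Lambda_1$. Fix a smooth function $b\ge0$ of integral one, supported in $(0,1)$, and put $b_j(y)=\beta^{-1}b((y-j\ell)/\beta)$. The $2n$ functions $b_j$ and $ib_j$ are orthogonal in $H^3$, with a common norm of order $\beta^{-7/2}$. Thus
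$$q(0)=\tilde q+\sum_jz_jb_j .$$
Here the real and imaginary parts of the $z_j$ are independent centered Gaussian variables, independent of $\tilde q$. Their standard deviation $\delta'$ satisfies $\Lambda^{-1}\le\delta'\le C\beta^{7/2}$.

Choose $n\to\infty$ so slowly that $\e n\log(n/\delta')\to0$. With probability tending to one, $\max|z_j|\le\beta^2$ and $\|\tilde q\|_\infty\le C\Lambda_1$. We condition on such a $\tilde q$.

Write $\Phi_j=A_jR_j(z_j)$, where $R_j$ is the transfer matrix across $[j\ell,j\ell+\beta]$. The matrices $A_j$ are now deterministic. On this short interval the integral of $|\lambda|+|\tilde q|$ is $O(c)$. Hence, for $|z|\le c$,
$$R_j=I+O(c),\qquad\partial_{\Re z}R_j=i\sigma_2+O(c),\qquad\partial_{\Im z}R_j=i\sigma_1+O(c).$$

We claim that if $\|E\|=1$, $|\det E|\le1/4$ and $0<\sigma\le c$, then
\begin{equation}\label{anti}
\mathbb P\big(|z_j|\le c,\ |\tr(ER_j(z_j))|\le\sigma\big)\le C\sigma/\delta' .
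\end{equation}
Indeed, $E$ is at a distance bounded below from the multiples of $\sigma_3$. So one of $\tr E$, $\tr(E\sigma_1)$, $\tr(E\sigma_2)$ has modulus at least an absolute constant $c_1$. We take $c\ll c_1$. If it is the first trace, the event is empty. Otherwise, the real part of a fixed unimodular multiple of $\tr(ER_j(z))$ has derivative at least $c_1/2$ in one of the two coordinate directions. Fubini's theorem then gives \eqref{anti}.

Take $\sigma=\delta'/n^2$. Let $P_0=A_0$ and $P_j=A_jR_jP_{j-1}$ for $1\le j<n$. Let $e$ be a top right singular vector of $A_j$, and $e'$ a top left singular vector of $P_{j-1}$, both of norm one. They are independent of $z_j$, and
$$\|P_j\|\ge\|A_j\|\,\|P_{j-1}\|\,|\tr(e'e^*R_j)| .$$
By \eqref{anti}, outside an event of probability $o(1)$ we have $\|P_{n-1}\|\ge\sigma^{n-1}\prod\|A_j\|$.

Finally, $\tr M=\tr(P_{n-1}R_0)$, and $P_{n-1}$ is independent of $z_0$. If $\|P_{n-1}\|\ge2$, we apply \eqref{anti} to $E=P_{n-1}/\|P_{n-1}\|$. Otherwise we use $r\ge1$. In both cases $r\ge\sigma\|P_{n-1}\|$ with probability tending to one. Since $\|\Phi_j\|_2\le C\|A_j\|$, we obtain $\mathcal P\le(C/\sigma)^nr$, and $(C/\sigma)^n=e^{o(1/\e)}$.
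\end{proof}

\begin{lemma}\label{wkblemma}
The data \eqref{wkb}, \eqref{data} satisfy \eqref{H}, with $B$ given by \eqref{B}.
\end{lemma}
\begin{proof}
The supremum of $|W|$ on a unit interval has Gaussian tails, so $\delta\|W\|_\infty\to0$ in probability. Make the unitary change of unknown given by $\exp(i\sigma_3S(\e y)/2\e)$. On the $j$-th block, with $x_j=j/n$, the matrix $U$ becomes uniformly $o(1)$-close to
$$\begin{pmatrix}-i(\lambda+k(x_j)/2)&A(x_j)\\-A(x_j)&i(\lambda+k(x_j)/2)\end{pmatrix}.$$
The eigenvalues of this constant matrix have real parts $\pm\gamma_0(x_j,\lambda)$.

The growth rate of such a system is stable under uniformly small perturbations. For the upper bound one uses an adapted norm. The lower bound is trivial if $\gamma_0=0$, and follows from an invariant cone if $\gamma_0>0$. By compactness in $x_j$, we get
$$\max_j\big|\ell^{-1}\log\|\Phi_j\|_2-\gamma_0(x_j,\lambda)\big|\to0 .$$
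Submultiplicativity then gives $d_\e((0,a),(0,b))\le B(b)-B(a)+o(1)$ for $0\le a\le b\le1$.

On the other hand, Proposition \ref{p0} gives $d_\e((0,0),(0,1))\ge B(1)-o(1)$. By the triangle inequality, the upper bounds on $[0,a]$, $[a,b]$ and $[b,1]$ must all be asymptotic equalities.
\end{proof}

\section{Propagation of the estimate by the flow}\label{s4}
\begin{prop}\label{pt}
For every $t\in\R$ there is $\Lambda=e^{o(1/\e)}$ such that, with probability tending to one,
$$\sup_y\|M(t/\e,y,\lambda)\|\le\Lambda\,r .$$
\end{prop}

Let $S_s$ be the flow of \eqref{NLS} on $H^2(\R/L\Z)$. It is global and $C^1$, and for fixed $L$ and bounded $s$ it is bounded, together with its derivative, on bounded sets \cite{Bo}. No uniformity in $L$ of these bounds will be used.

We regard $M=M(y,\lambda)$ as a function of $q\in H^2$. For $a\in\C$ we consider the vector field
$$X_a(q)=2i\big(aM_{12}-\bar a\,\overline{M_{21}}\big)\in H^3 .$$
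These are the classical squared eigenfunction symmetries \cite{FT}. We write $X_aF$ for the derivative of a function $F$ along $X_a$, and we put $D=\frac12(X_1+iX_i)$.

\begin{lemma}\label{alg}
We have $X_a\tr M=0$ and $dS_s(q)X_a(q)=X_a(S_sq)$. Along solutions of \eqref{NLS},
\begin{equation}\label{key}
\partial_s\|M\|_2^2=-4\eta^2\,D\,\tr\big((-4i\lambda\sigma_3+2Q)M\big).
\end{equation}
\end{lemma}
\begin{proof}
Write $b=M_{12}$, $c=M_{21}$ and $p=(M_{11}-M_{22})/2$. The equations $M_y=[U,M]$ and $M_s=[V,M]$ give
\begin{gather*}
b_y=-2i\lambda b-2qp,\qquad c_y=2i\lambda c-2\bar qp,\qquad p_y=qc+\bar qb,\\
b_s=(2i|q|^2-4i\lambda^2)b-(4\lambda q+2iq_y)p,\qquad c_s=(4i\lambda^2-2i|q|^2)c-(4\lambda\bar q-2i\bar q_y)p .
\end{gather*}
Therefore
$$ib_s+b_{yy}+4|q|^2b+2q^2c=0,\qquad -ic_s+c_{yy}+4|q|^2c+2\bar q^2b=0 .$$
So $X_a(S_sq)$ solves the linearization of \eqref{NLS}, and it must equal $dS_s(q)X_a(q)$.

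For a second spectral parameter $\zeta$, set
$$K=\frac{aM}{\zeta-\lambda}-\frac{\bar aM^*}{\zeta-\bar\lambda}.$$
We have $M^*_y=[U(\bar\lambda),M^*]$, and hence
$$K_y-[U(\zeta),K]=i[\sigma_3,aM-\bar aM^*]=X_aQ .$$
Since $K$ is periodic in $y$, it follows that $X_aM(y,\zeta)=[K,M(y,\zeta)]$. Letting $\zeta\to\lambda$ gives
$$X_aM=a[M,\partial_\lambda M]+\frac{\bar a}{2i\eta}[M,M^*].$$
This matrix has trace zero. The operator $D$ selects the coefficient of $\bar a$, so
$$DM=\frac{[M,M^*]}{2i\eta},\qquad DQ=-i[\sigma_3,M^*].$$
In particular $2\tr(DQ\,M)=-4\eta\tr(\sigma_3DM)$. As $-4i\lambda=-4i\xi+4\eta$, we get
$$D\tr\big((-4i\lambda\sigma_3+2Q)M\big)=\tr\big((-4i\xi\sigma_3+2Q)DM\big).$$
On the other hand, by \eqref{herm},
$$\partial_s\tr(M^*M)=\tr\big((V+V^*)[M,M^*]\big)=(2i\eta)^2\tr\big((-4i\xi\sigma_3+2Q)DM\big).$$
This proves \eqref{key}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pt}]
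Define
$$\mathcal N(q)=\frac1{r^2}\int_0^L\|M\|_2^2\,dy,\qquad
\mathcal G(q)=\frac1r\int_0^L\tr\big((-4i\lambda\sigma_3+2Q)M\big)dy,\qquad Z_a=\frac{X_a}r .$$
By Cauchy--Schwarz,
\begin{equation}\label{CS}
|\mathcal G|\le C\big(|\lambda|\sqrt L+\|q\|_{L^2}\big)\,\mathcal N^{1/2}.
\end{equation}
The function $r$ is invariant under $S_s$ and under $X_a$. Lemma \ref{alg} therefore gives
\begin{equation}\label{pull}
\frac d{ds}\,\mathcal N(S_sq)=-2\eta^2\,(Z_1+iZ_i)(\mathcal G\circ S_s)(q).
\end{equation}
The vector fields on the right are evaluated at the initial datum, whose law is known.

\smallskip
\emph{A cutoff.} Let $\theta$ be smooth, with $0\le\theta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $n$ and $\Lambda_0$ from Proposition \ref{p0}, put
$$w(q)=\theta\Big(\frac{\mathcal P^2}{\Lambda_0^2r^2}\Big)\,\theta\Big(\frac{\|q\|_{H^2}^2}{\Lambda_0^2}\Big).$$
Then $w(q(0))=1$ with probability tending to one. We claim that on the support of $w$, for $a\in\{1,i\}$ and $h\in H^2$,
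\begin{equation}\label{bounds}
\mathcal N\le\Lambda,\qquad\|Z_a\|_{H^3}\le\Lambda,\qquad\|dZ_a\,h\|_{H^3}+|dw\,h|\le\Lambda\|h\|_{H^2}.
\end{equation}

By \eqref{herm}, a transfer matrix over a length at most $\ell$ has norm at most $e^{\eta\ell}=e^{o(1/\e)}$. Splitting a period into complete blocks and at most four remainders, we get for $y\le y'\le y+L$
$$\|\Phi(y+L,y')\|\,\|\Phi(y',y)\|\le e^{4\eta\ell}\,\mathcal P\le\Lambda r .$$
By Duhamel's formula it follows that
$$\sup_y\|M\|\le\Lambda r,\qquad\sup_y\|dM\,h\|\le\Lambda r\|h\|_{L^1},\qquad\|d\Phi_j\,h\|\le\Lambda\|h\|_{L^1}.$$
As $\|\Phi_j\|_2\ge1$, the derivatives of $\log r$ and $\log\mathcal P$ in the direction $h$ are bounded by $\Lambda\|h\|_{L^1}$.

To bound three derivatives in $y$, we use $M_y=[U,M]$ and $(dM\,h)_y=[U,dM\,h]+[dQ\,h,M]$. This costs only powers of $L$ and of $\|q\|_{H^2}\le\Lambda$, and proves \eqref{bounds}.

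\smallskip
\emph{Integration by parts.} We condition on $q_0$ if it is random. We recall the $L^2$ bound for the Gaussian divergence \cite[\S1.3]{Nu}. Let $Y:H^2\to H^3$ be $C^1$ and bounded, with bounded derivative. Then there is a random variable $\mathrm{div}\,Y$ such that
$$\E[YF]=\E[F\,\mathrm{div}\,Y]$$
for every $C^1$ function $F$ that is bounded with bounded derivative. Moreover,
$$\E(\mathrm{div}\,Y)^2\le\delta^{-2}\,\E\|Y\|_{H^3}^2+\E\|dY\|_{HS(H^3)}^2 .$$
All expectations are taken at $q=q_0+\delta W$.

We take $Y=wZ_a$. The embedding $H^3\subset H^2$ has Hilbert--Schmidt norm $O(\sqrt L)$. So \eqref{bounds} and $\delta^{-1}\le\Lambda$ give $\E(\mathrm{div}\,Y)^2\le\Lambda$. With $F=w\,\mathcal G\circ S_s$ we obtain
$$\E\big[w^2Z_a(\mathcal G\circ S_s)\big]=\E\big[w\,(\mathcal G\circ S_s)\,(\mathrm{div}\,Y-Z_aw)\big].$$

Let $E(s)=\E[w^2\,\mathcal N\circ S_s]$. By \eqref{pull}, \eqref{CS}, \eqref{bounds} and the conservation of mass,
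$$|E'(s)|\le\Lambda\,E(s)^{1/2},\qquad E(0)\le\Lambda .$$
Here $\Lambda$ does not depend on $s$. Hence $E(t/\e)\le\Lambda(1+|t|/\e)^2=e^{o(1/\e)}$.

By Markov's inequality, $\mathcal N(q(t/\e))\le\Lambda$ with probability tending to one. Finally $\log\|M\|_2$ is $2\eta$-Lipschitz in $y$ by \eqref{herm}, so $\sup_y\|M\|_2^2\le C(\eta)\,r^2\mathcal N$. This proves the proposition.
\end{proof}

\section{Proof of the third part of Theorem \ref{th}}\label{s5}
The map $X\mapsto x=X+2tk(X)$ is an increasing diffeomorphism of $\R$. We claim that
\begin{equation}\label{explicit}
J(t,x,\lambda)=B(X,\lambda)+\eta t\big(2k(X)+4\xi\big).
\end{equation}
For this function, $J-\eta(x+4\xi t)=B(X,\lambda)-\eta X$ is bounded, and \eqref{growth} holds. By uniqueness it remains to check \eqref{adm}.

Wherever $A=0$ we have $\gamma_0=\eta$. The assumptions of part (iii) therefore give
\begin{equation}\label{mono}
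\gamma_0+2\eta tk'\ge0\quad\text{on }\R\times\C_+ .
\end{equation}
Let $Y\le X$, and let $u$ be the right side of \eqref{explicit} minus $B(Y,\cdot)$. The function $u$ is continuous and subharmonic. It is harmonic outside the union of the slits attached to the points $X'\in[Y,X]$. On the slit attached to $X'$ we have $4\xi=-2k(X')$, so that
$$u\ge\int_{X'}^X\big(\gamma_0+2\eta tk'\big)\ge0$$
by \eqref{mono}.

At a point of these slits, $|u|=u$ is thus at most the mean of $u$ on small circles, and hence at most the mean of $|u|$. Away from the slits, $|u|$ is the modulus of a harmonic function. So $|u|$ is subharmonic. For $Y\ge X$ the same argument applies to $-u$. This proves \eqref{explicit}.

The second term in \eqref{explicit} is harmonic in $\lambda$. Hence
$$f(t,x,\cdot)\,dx=\frac1{2\pi}\Delta\gamma_0(X,\cdot)\,dX .$$
By \eqref{obs}, the limit of $\kappa^2dx$ is $4A(X)^2dX$. The proof of Theorem \ref{th} is complete.

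\end{document}
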